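\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amscd}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\MTM}{\operatorname{MTM}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
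\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Gaussian Moments and the Factorial Conjecture]{The Gaussian Moments Conjecture\\ and the Factorial Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the tori $T\subseteq\SO(n)$ for which the Gaussian Moments Conjecture holds for all $T$-invariant polynomials. For $n\ge3$, where the unrestricted conjecture is false, they are exactly the maximal tori. As a consequence, the Factorial Conjecture of van den Essen, Wright and Zhao is true in every dimension. We also show that a nonzero complex polynomial has infinitely many nonzero moments on every polytope. The proofs use the weights of mixed twistor $\DD$-modules.
\end{abstract}

\maketitle

\section{\bf Introduction}

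Let $X=(X_1,\dots,X_n)$ be a vector of independent standard Gaussian variables. Polynomials have complex coefficients throughout. Derksen, van den Essen and Zhao \cite{DEZ} proposed the following.

\begin{conjecture}[Gaussian Moments Conjecture ${\bf GMC}(n)$]
If $P$ is a polynomial with $\E(P(X)^m)=0$ for all $m\ge1$, then every polynomial $Q$ satisfies $\E(P(X)^mQ(X))=0$ for $m\gg0$.
\end{conjecture}

Their main result \cite[Theorem 1.6]{DEZ} derives the Jacobian Conjecture from the truth of ${\bf GMC}(n)$ for all $n$. Its conclusion and its hypothesis were both refuted in July 2026. Alp\"oge found a counterexample to the Jacobian Conjecture in dimension three (see \cite{E}), and Long \cite{L1} disproved ${\bf GMC}(n)$ for $n\ge3$. Wilson \cite{W} then proved ${\bf GMC}(2)$. It remains to find out which part of the hypothesis is true in every dimension, and which of its consequences survive.

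A second consequence is drawn in \cite[Remark 1.4]{DEZ}, namely the analogue of the conjecture for exponential variables. This is a weak form of the following conjecture of van den Essen, Wright and Zhao \cite[Conjecture 4.2]{EWZ}.

\begin{conjecture}[Factorial Conjecture ${\bf FC}(n)$]
Let $L:\C[x_1,\dots,x_n]\to\C$ be the linear map with $L(x^\alpha)=\alpha_1!\cdots\alpha_n!$. If $L(P^m)=0$ for all $m\ge1$, then $P=0$.
\end{conjecture}

The case $n=1$ and several classes of polynomials of special shape are treated in \cite{EWZ}. Liu and Sun \cite{LS} settled homogeneous polynomials in two variables. We know of no earlier proof of ${\bf FC}(n)$ for any $n\ge2$.

By a torus in $\SO(n)$ we mean a closed connected abelian subgroup. Our main result is:

\begin{theorem}\label{main}
Let $T$ be a torus in $\SO(n)$.
\begin{enumerate}
\item[(a)] If $T$ is maximal, then every nonzero $T$-invariant polynomial $P$ has $\E(P(X)^m)\ne0$ for infinitely many $m$.
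\item[(b)] If $T$ is not maximal and $n\ge3$, then there are $T$-invariant polynomials $P,Q$ with $\E(P(X)^m)=0$ and $\E(P(X)^mQ(X))\neq0$ for all $m\ge1$.
\end{enumerate}
\end{theorem}

Together with \cite{W}, this shows that ${\bf GMC}(n)$ holds for all $T$-invariant $P$ if and only if $T$ is maximal or $n\le2$. The classification of Long and Wilson is the case $T=\{1\}$. Part (a) in even dimensions gives:

\begin{corollary}\label{FC}
${\bf FC}(n)$ is true for all $n\ge1$.
\end{corollary}

Part (a) is a special case of a statement about polyhedra. A \emph{polyhedron} is an intersection of finitely many closed half-spaces that has nonempty interior.

\begin{theorem}\label{poly}
Let $\Omega\subseteq\R^l$ be a polyhedron, and let $\ell$ be a real linear form such that all polynomials are integrable against $e^{-\ell}$ on $\Omega$. Let $\sigma$ be either the measure $e^{-\ell(x)}dx$ on $\Omega$, or the measure $e^{-\ell(x)-y^2/2}dx\,dy$ on $\Omega\times\R$. If $P$ and $Q$ are polynomials with $P\ne0$, then
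$$
\int P^mQ\,d\sigma=0\ \text{ for } m\gg0\quad\Longrightarrow\quad \int P^mQ\,d\sigma=0\ \text{ for all } m\ge0.
$$
In particular, $\int P^m\,d\sigma\ne0$ for infinitely many $m$.
\end{theorem}

\begin{remark}
With $\ell=0$, this proves Zhao's Moment Vanishing Conjecture \cite[Conjecture 3.2]{Z} for all polytopes with positive polynomial densities. The square and the disk are listed as open cases in \cite[Remark 1.3]{DEZ}. For the disk the conjecture fails; see Remark \ref{disk}.
\end{remark}

\begin{remark}
In view of \cite{L1,W}, the assertion that ${\bf GMC}(n)$ implies the Jacobian Conjecture in dimension $n$, for each $n$, is equivalent to the Jacobian Conjecture in the plane. We do not settle that problem.
\end{remark}

Duistermaat and van der Kallen \cite{DK}, and in one variable Pakovich \cite{P} (see also \cite{FPYZ}), studied vanishing moments through the singularities of their generating function. We work with the underlying $\DD$-module on the line, and with Beilinson's unipotent twists \cite{B}. The point is that, for $P\neq0$, the zeroth moment can be nonzero while all later ones vanish only if the integral involves cohomology of weight at least $2$. An exponential variable contributes weight $0$, and a Gaussian variable contributes weight $1$. The weights come from Mochizuki's theory of mixed twistor $\DD$-modules, which we quote without proof.

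\section{\bf Background}

Varieties are smooth and quasi-projective over $\C$, and modules are algebraic left $\DD$-modules. We write $\MTM(Z)$ for the category of algebraic mixed twistor $\DD$-modules on $Z$. An object and its underlying module are denoted by the same letter. For $a:Z\to\pt$ we put $H^q(Z,N)=\HH^q(a_*N)$ and $H^q_c(Z,N)=\HH^q(a_!N)$.

For a holonomic module $N$, the space $H^q(Z,N)$ is zero if $q<-\dim Z$. If $Z$ is affine, it is also zero for $q>0$, so $H^0(Z,-)$ is right exact. On affine space,
$$
H^0(\A^n,N)=N\Big/\sum_i\partial_iN .
$$

The next theorem collects what we need from \cite{M1} (pure objects) and \cite{M2} (mixed objects; the algebraic theory is in Chapter 14). There is a summary in \cite[\S3]{M3}. As in \cite{M1}, we use the version of the theory in which pure objects correspond to semisimple modules.

\begin{theorem}[Mochizuki]\label{MTM}\leavevmode
\begin{enumerate}
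\item The category $\MTM(Z)$ is abelian and has an exact faithful functor to holonomic modules. Every object has a finite weight filtration $W$, and the functors $\gr^W_w$ are exact. The Tate twist $N\mapsto N(1)$ lowers weights by $2$ and keeps the underlying module.
\item The pure objects of a given weight form a semisimple category, and their underlying modules are semisimple. The category $\MTM(\pt)$ has tensor products and duals, and every subspace of a pure object of it underlies a subobject.
\item The functors $p_*,p_!,p^*,p^!,\boxtimes,\otimes$ and the adjunctions $(p^*,p_*)$, $(p_!,p^!)$ lift from holonomic modules to $D^b\MTM$.
\item Let $N$ be pure of weight $w$. If $p$ is projective, then $p_!=p_*$ and $\HH^qp_*N$ is pure of weight $w+q$. If $j$ is an affine open embedding and $j_!N\to j_*N$ is an isomorphism, then $j_*N$ is pure of weight $w$.
\item For a regular function $g$ on $Z$, the module $\OO_Ze^g$ underlies a pure object $E^g_Z$ of weight $\dim Z$. If $i:Z'\to Z$ is a smooth closed subvariety of codimension $d$, then $i^*E_Z^g=E^g_{Z'}[d]$ and $i^!E^g_Z=E_{Z'}^g(-d)[-d]$.
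\item On $\A^1\setminus\{0\}$, the connections $\LL_k=\OO\otimes\C[s]/(s^k)\cdot t^s$ underlie variations of mixed twistor structure, with $\LL_1$ the unit for $\otimes$. For $r\ge1$ there are exact sequences
$$
0\to\LL_1(r)\xrightarrow{\ s^r\ }\LL_{r+1}\to\LL_r\to0,
$$
and reduction modulo $s$ underlies a morphism $\LL_k\to\LL_1$.
\item Every object on a curve is a variation of mixed twistor structure on some dense open subset $U$. For two such variations $S$ and $N$ on $U$, the space $\Hom_\DD(S,N)$ underlies an object $H\in\MTM(\pt)$, and evaluation underlies a morphism $H\boxtimes S\to N$.
\end{enumerate}
\end{theorem}

Part (7) comes from applying the adjunction $a^*a_*\to\mathrm{id}$ to $S^\vee\otimes N$. By (1), exactness and invertibility can be tested on underlying modules. In particular, base change and the projection formula carry over.

Let $f\ne0$ be a polynomial on $\A^n$, and let $J:\{f\ne0\}\to\A^n$ be the inclusion. For $N\in\MTM(\A^n)$ put
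$$
\Pi_k^!N=J_!(J^*N\otimes f^*\LL_k),\qquad \Pi_k^*N=J_*(J^*N\otimes f^*\LL_k).
$$
These constructions are exact in $N$ and in $\LL_k$. The module underlying $\Pi^*_kN$ is $N[1/f]\otimes\C[s]/(s^k)\cdot f^s$. For objects on the line with coordinate $t$, we use the same notation with $f=t$. The following is the key lemma of \cite{B}; see also \cite[\S4.2]{BB}.

\begin{theorem}[Beilinson]\label{Bei}
For each $N$ there is a power of $s$, independent of $k$, that annihilates the kernel and the cokernel of $\Pi_k^!N\to\Pi_k^*N$.
\end{theorem}

We also need a Bernstein--Sato equation for two polynomials. It is proved in \cite{S,Gy}; for the passage from the local to the global form see \cite[\S1.2]{BVWZ}.

\begin{theorem}[Sabbah, Gyoja]\label{SG}
For nonzero polynomials $f$ and $h$ there are $\Theta\in\DD[s,\eps]$ and $b\in\C[s,\eps]$ with
$$
b\,f^sh^\eps=\Theta\, f^{s+1}h^{\eps+1},
$$
where $b$ is a product of factors $\alpha s+\beta\eps+\gamma$ with $\alpha,\beta\in\Q_{\ge0}$ and $\gamma\in\Q_{>0}$.
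\end{theorem}

Finally, let $g$ and $h\ne0$ be polynomials on $\A^n$. With $j:\{h\ne0\}\to\A^n$ the inclusion, define
$$
\FF=j_!j^*E^g_{\A^n},\qquad \GG=\DD[\eps]\,h^\eps e^g\subseteq\C[x,h^{-1},\eps]\,h^\eps e^g .
$$
For large $d$, the reduction of $\DD[\eps]h^{\eps+d}$ modulo $\eps$ is $j_!\OO$ (\cite{Gi}, \cite[Theorem 2.5.1]{BVWZ}). Since the roots of the $b$-function of $h$ are negative \cite{K}, one may take $d=0$. Twisting by $e^g$ gives an isomorphism of modules
\begin{equation}\label{pres}
\FF\cong\GG/\eps\GG .
\end{equation}
We write $\rho\in\FF$ for the class of $h^\eps e^g$.

\section{\bf Reduction of Moment Vanishing to a Bound on Weights}

We first show that the cohomology groups we shall meet have no negative weights.

\begin{definition}
A complex on a variety $Y$ is \emph{basic} if it is a shift of $p_*E_Z^g(-d)$, where $d\ge0$ and $(p,g):Z\to Y\times\A^1$ is projective. Let $\BB(Y)$ be the triangulated subcategory of $D^b\MTM(Y)$ generated by the basic complexes.
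\end{definition}

\begin{lemma}\label{basic}
If $(p,g):Z\to Y\times\A^1$ is projective, then $p_!E^g_Z=p_*E_Z^g$, and $\HH^qp_*E_Z^g$ is pure of weight $\dim Z+q$. The cohomology of every complex in $\BB(\pt)$ has weights $\ge0$.
\end{lemma}

\begin{proof}
Choose an open embedding $u:Z\to\bar Z$ with normal crossing boundary such that $(p,g)$ extends to a projective morphism $\bar Z\to Y\times\mathbb P^1$. The boundary is the polar locus of $g$, and $g$ has no indeterminacy. In this situation $u_!\OO e^g\to u_*\OO e^g$ is an isomorphism. The first assertion now follows from Theorem \ref{MTM}(4), because $\bar Z\to Y$ is projective. For $Y=\pt$ only degrees $q\ge-\dim Z$ occur, which gives the second assertion.
\end{proof}

\begin{lemma}\label{generate}
Let $p:Z\to Y$ be a morphism, $g$ a regular function on $Z$, and $j:U\to Z$ a dense open subset. Then $p_*j_!E_U^g$ and $p_!E_Z^g$ lie in $\BB(Y)$.
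\end{lemma}

\begin{proof}
By resolution of singularities, we may choose a projective morphism $(p',g'):Z'\to Y\times\A^1$, an open subset $u:Z''\to Z'$, and a projective birational map $\pi:Z''\to Z$ over $Y\times\A^1$, with the following properties. The map $\pi$ is an isomorphism over $U$, and both $Z'\setminus U$ and $Z'\setminus Z''$ are simple normal crossing divisors. If $j'':U\to Z''$ is the inclusion, then $j_!=\pi_*j''_!$. Hence $p_*j_!E_U^g=p'_*u_*j''_!E_U^g$.

For a smooth hypersurface $i:D\to V$ with complement $v$, Theorem \ref{MTM}(5) gives exact sequences
\begin{gather}
0\to i_*E_D^g\to v_!v^*E_V^g\to E_V^g\to0,\label{ex1}\\
0\to E_V^g\to v_*v^*E_V^g\to i_*E_D^g(-1)\to0.\label{ex2}
\end{gather}
Apply \eqref{ex1} to the components of $Z''\setminus U$, one at a time, and then apply \eqref{ex2} to the components of $Z'\setminus Z''$. This shows that $u_*j''_!E_U^g$ is an iterated extension of objects $E_{D}^{g'}(-d)$, where $d\geq0$ and $D$ is a smooth closed stratum of $Z'$. Their images under $p'_*$ are basic.

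For $p_!E_Z^g$, take $U=Z$. Then $p_!E^g_Z=p'_!u_!E^g_Z$, and we use only \eqref{ex1} and Lemma \ref{basic}.
\end{proof}

\begin{proposition}\label{effective}
Let $N$ be a subquotient of a cohomology object of a complex in $\BB(\A^1)$. Then $H^0(\A^1,\Pi_1^!N)$ has weights $\ge0$.
\end{proposition}

\begin{proof}
The conclusion passes to extensions, direct summands and twists by $(-1)$. Every simple subquotient of $N$ is a subquotient of a cohomology object of a basic complex. That object is pure, so the simple subquotient is a direct summand of it. We may therefore assume that $N=\HH^q\CC$, where $\CC=p_*E_Z^g=p_!E_Z^g$ is basic.

Let $j$ and $i$ be the inclusions of $\A^1\setminus\{0\}$ and $\{0\}$. The cohomology of a module on $\A^1$ lies in two adjacent degrees, so $H^0(\A^1,j_!j^*N)$ is a subquotient of $H^q(\A^1,j_!j^*\CC)$. The triangle $j_!j^*\CC\to\CC\to i_*i^*\CC$ gives long exact sequences
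\begin{gather*}
\cdots\to H_c^q(Z\setminus p^{-1}(0),E^g)\to H^q_c(Z,E^g)\to\HH^qi^*\CC\to\cdots,\\
\cdots\to H^q(\A^1,j_!j^*\CC)\to H^q(Z,E^g)\to\HH^qi^*\CC\to\cdots .
\end{gather*}
By Lemmas \ref{basic} and \ref{generate}, the first sequence shows that all $\HH^qi^*\CC$ have weights $\ge0$. The second then gives the same bound for $H^q(\A^1,j_!j^*\CC)$.
\end{proof}

Next we show that the sections all of whose moments vanish form a subobject. This needs an argument, since a submodule of an object of $\MTM$ need not underlie a subobject.

\begin{proposition}\label{sub}
Let $M\in\MTM(\A^1)$, and let $\Phi:H^0(\A^1,M)\to V$ be a morphism in $\MTM(\pt)$. Regard $\Phi$ as a linear map on $M$ that vanishes on $\partial_tM$. Then
$$
K=\{\mu\in M\mid\Phi(t^m\mu)=0\text{ for all }m\ge0\}
$$
underlies a subobject of $M$.
\end{proposition}

\begin{proof}
We have $\Phi(t^m\partial_t\mu)=-m\,\Phi(t^{m-1}\mu)$. So $K$ is a submodule, and it is the largest submodule on which $\Phi$ vanishes. Divide $M$ by a maximal subobject contained in $K$; by right exactness, $\Phi$ descends to the quotient. We may thus assume that $K$ contains no nonzero subobject, and we must prove $K=0$. Suppose instead that $K$ has a simple submodule $K_0$.

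We claim that there are $N\in\MTM(\A^1)$, $H\in\MTM(\pt)$, a morphism $e:H\boxtimes N\to M$ and a vector $\varphi\in H$ such that the module map $e(\varphi\boxtimes-):N\to M$ has image $K_0$.

If $K_0$ is supported at a point, with inclusion $i$, take for $N$ the direct image under $i$ of the unit object. Take $H=\HH^0i^!M$, and let $e$ be the adjunction map. Every module map $N\to M$ then has the form $e(\varphi\boxtimes-)$.

Otherwise, choose $u:U\to\A^1$ such that $S=u^*\gr^WM$ and $u^*M$ are variations as in Theorem \ref{MTM}(7). The module $S$ is semisimple and has $u^*K_0$ as a composition factor. So there is a module map $\varphi:S\to u^*M$ with image $u^*K_0$. Take $N=u_!S$ and $H=\Hom_\DD(S,u^*M)$, and let $e$ be adjoint to evaluation. The map $e(\varphi\boxtimes-)$ is nonzero and, by adjunction, factors through $K_0$. This proves the claim.

Now $\Phi\circ H^0(e)$ defines a morphism $H\to H^0(\A^1,N)^\vee\otimes V$ in $\MTM(\pt)$. Its kernel $H'$ is a subobject containing $\varphi$. The image of $H'\boxtimes N$ in $M$ is then a nonzero subobject on which $\Phi$ vanishes. It lies in $K$, which is a contradiction.
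\end{proof}

For the rest of this section we fix polynomials $f\neq0$, $h\ne0$ and $g$ on $\A^n$, and we take $\FF$ and $\rho$ as in \eqref{pres}.

\begin{lemma}\label{lift}
For every $k\ge1$ there is a section $v$ of $\Pi_k^!\FF$ that maps to $\rho f^s$ in $\Pi_k^*\FF$, and maps to $\rho$ under $\Pi_k^!\FF\to\Pi_1^!\FF\to\FF$.
\end{lemma}

\begin{proof}
The map $\Pi^!_k\FF\to\Pi^*_k\FF$ is an isomorphism where $f\neq0$. So some section maps to $f^{d}\rho f^s$ for some $d$. Its image in $\FF$ agrees with $f^d\rho$ where $f\ne0$. After multiplying by a further power of $f$ and increasing $d$, we obtain a section $v_0$ whose two images are $f^d\rho f^s$ and $f^d\rho$.

Iterating Theorem \ref{SG} and conjugating by $e^g$ gives
$$
b(s,\eps)\,f^sh^\eps e^g=\Theta(s,\eps)\,(fh)^df^sh^\eps e^g,\qquad b(0,0)\ne0 .
$$
This is an identity in $\GG[1/f][s]f^s$. Reducing it modulo $\eps$ and $s^k$ gives
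$$
b(s,0)\,\rho f^s=\Theta(s,0)\,(fh)^d\rho f^s\quad\text{in }\Pi^*_k\FF.
$$
If we first set $s=0$, we get an identity in $\GG$ itself, because $\GG$ has no $f$-torsion. Reducing that identity modulo $\eps$ gives
$$
b(0,0)\,\rho=\Theta(0,0)\,(fh)^d\rho\quad\text{in }\FF.
$$
The polynomial $b(s,0)$ is invertible modulo $s^k$, so $v=b(s,0)^{-1}\Theta(s,0)h^dv_0$ has both required properties.
\end{proof}

\begin{theorem}\label{weight}
Let $\Phi:H^0(\A^n,\FF)\to V$ be a morphism in $\MTM(\pt)$, where $V$ has weights $\le1$. If $\omega$ is a polynomial with $\Phi(f^m\omega\rho)=0$ for $m\gg0$, then $\Phi(\omega\rho)=0$.
\end{theorem}

\begin{proof}
Since $f:\A^n\to\A^1$ is affine, $f_*\FF$ lies in degrees $\le0$. Put $M=\HH^0f_*\FF$, so that $H^0(\A^1,M)=H^0(\A^n,\FF)$. Let $K\subseteq M$ be the subobject given by Proposition \ref{sub}, and let $\mu\in M$ be the class of $\omega\rho$. Then $t^m\mu$ is the class of $f^m\omega\rho$, and the hypothesis says that
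\begin{equation}\label{inK}
t^m\mu\in K\quad\text{for }m\gg0.
\end{equation}

\smallskip
\emph{Step 1: a comparison map.} Define
\begin{align*}
A_k&=H^0(\A^n,\Pi_k^!\FF), & A_k^*&=H^0(\A^n,\Pi_k^*\FF),\\
B_k&=H^0(\A^1,\Pi_k^!K), & B_k^*&=H^0(\A^1,\Pi_k^*K).
\end{align*}
By the projection formula, $f_*\Pi_k^!\FF$ and $f_*\FF\otimes\LL_k$ agree away from $t=0$. Adjunction therefore gives a morphism $\Pi_k^!f_*\FF\to f_*\Pi_k^!\FF$, and we also have $\Pi_k^*f_*\FF=f_*\Pi_k^*\FF$. Take top cohomology and compose with the inclusion $K\subseteq M$. We obtain commutative squares in $\MTM(\pt)$,
$$
\begin{CD}
B_k @>\gamma>> A_k\\
@V\alpha VV @VV\alpha V\\
B_k^* @>\gamma^*>> A_k^*,
\end{CD}
$$
which are natural in $\LL_k$ and $\C[s]$-linear. Put $C_k=A_k/\gamma(B_k)$.

The composite $B_1\to A_1\to H^0(\A^n,\FF)$ factors through $H^0(\A^1,K)$, where $\Phi$ vanishes. So $\Phi$ induces a morphism $\bar\Phi:C_1\to V$.

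\smallskip
\emph{Step 2: the class of $\omega\rho$ is torsion.} By Theorem \ref{Bei} and the long exact cohomology sequences, there is $c\ge1$ such that, for all $k$, the element $s^c$ annihilates the kernels and cokernels of both maps $\alpha$. Put $r=2c$ and $k=r+1$. Take $v$ from Lemma \ref{lift}, and let $a\in A_k$ be the class of $\omega v$. The image $\bar a\in C_1$ of $a$ satisfies
$$
\bar\Phi(\bar a)=\Phi(\omega\rho).
$$

Under the identification $A_k^*=H^0(\A^1,\Pi_k^*M)$, the element $\alpha(a)$ is the class of $\mu t^s$. By \eqref{inK} we have $\mu\in K[1/t]$, so $\alpha(a)\in\gamma^*(B_k^*)$. Hence $s^c\alpha(a)=\gamma^*\alpha(b)=\alpha\gamma(b)$ for some $b\in B_k$. It follows that $s^c(s^ca-\gamma(b))=0$, and so $s^ra\in\gamma(B_k)$. Thus $\bar a$ lies in the subobject
$$
C'=\ker\bigl(s^r:C_1\to C_{r+1}(-r)\bigr).
$$

\smallskip
\emph{Step 3: the torsion has weights $\ge2$.} By Lemmas \ref{basic} and \ref{generate}, applied to the open set $\{fh\ne0\}$, the object $H^{-1}(\A^n,\Pi_1^!\FF)$ has weights $\ge0$. By Lemma \ref{generate} we have $f_*\FF\in\BB(\A^1)$, so Proposition \ref{effective} shows that $B_1$ has weights $\ge0$. Now $\LL_r$ is an iterated extension of the objects $\LL_1(i)$ with $0\le i\le r-1$. Therefore
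\begin{equation}\label{bound}
H^{-1}(\A^n,\Pi_r^!\FF)\text{ and }B_r\text{ have weights }\ge2-2r.
\end{equation}
Theorem \ref{MTM}(6) gives exact sequences
\begin{gather*}
H^{-1}(\A^n,\Pi_r^!\FF)(-r)\to A_1\xrightarrow{\ s^r\ }A_{r+1}(-r),\\
B_1\xrightarrow{\ s^r\ }B_{r+1}(-r)\to B_r(-r).
\end{gather*}
Let $w\le1$. By \eqref{bound}, the map $\gr^W_w(s^r)$ is injective in the first sequence and surjective in the second.

Suppose that $x\in\gr_w^WA_1$ satisfies $s^rx=\gamma(y)$ with $y\in\gr^W_w(B_{r+1}(-r))$. By surjectivity, $y=s^ry'$ for some $y'\in\gr^W_wB_1$. By injectivity, $x=\gamma(y')$. Since $\gr^W_w$ is exact, this shows that $\gr_w^WC'=0$.

So $C'$ has weights $\ge2$, while $V$ has weights $\le1$. Hence $\bar\Phi$ vanishes on $C'$, and $\Phi(\omega\rho)=\bar\Phi(\bar a)=0$.
\end{proof}

\begin{remark}
The bound on the weights of $V$ is optimal. The Gaussian integral in two variables has weight $2$, and the conclusion fails for $f=x_1+ix_2$ and $\omega=1$.
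\end{remark}

\section{\bf Polyhedra and the Factorial Conjecture}

We use the notation of Theorem \ref{poly}. Let $\kappa\in\{0,1\}$ be the number of Gaussian coordinates, and put $n=l+\kappa$. Write $d\sigma=e^g\,dx$ on $\Omega'=\Omega\times\R^\kappa$, where $x$ now stands for all $n$ coordinates. Let $h$ be the product of the affine functions that define $\Omega$, with signs chosen so that each is positive in the interior. We take $\FF$, $\GG$ and $\rho$ as in \eqref{pres}.

\begin{proposition}\label{pure}
The object $H^0(\A^n,\FF)$ is pure of weight $\kappa$.
\end{proposition}

\begin{proof}
Remove the hyperplanes of $\{h=0\}$ one at a time, using \eqref{ex1} and base change. By induction on their number, $\FF$ is an iterated extension of objects $E^g_{\Lambda\times\A^\kappa}$, where $\Lambda$ is an affine subspace of $\A^l$. It suffices to show that every cohomology group of such an object is pure of weight $\kappa$.

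If $\ell$ is not constant on $\Lambda$, use it as a coordinate $z$. The operator $\partial_z-1$ is bijective on $\C[z]$, so all cohomology vanishes.

If $\ell$ is constant on $\Lambda$, then restriction to $\{\text{point}\}\times\A^\kappa$ is an isomorphism on cohomology, up to a shift in degree. For $\kappa=0$ this gives weight $0$. For $\kappa=1$ the only nonzero group is $H^0(\A^1,E^g)$, where $g$ is $-y^2/2$ plus a constant. The map $g:\A^1\to\A^1$ is finite, so this group is pure of weight $1$ by Lemma \ref{basic}.
\end{proof}

\begin{proposition}\label{integral}
There is a linear form $I$ on $H^0(\A^n,\FF)$ such that $I(\omega\rho)=\int\omega\,d\sigma$ for every polynomial $\omega$.
\end{proposition}

\begin{proof}
Let $u=\Theta(\eps)h^\eps e^g\in\GG$, and let $\Theta^t$ be the formal adjoint of $\Theta$. When the real part of $\eps$ is large, integration by parts produces no boundary terms, and
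$$
\int_{\Omega'}u\,dx=\int_{\Omega'}\bigl(\Theta(\eps)^t1\bigr)\,h^\eps e^g\,dx .
$$
The right side is holomorphic for $\operatorname{Re}\eps>0$, and it has a limit as $\eps\to0^+$. By analytic continuation, this limit depends only on $u$. We call it $I(u)$; explicitly,
$$
I(u)=\int\Theta(0)^t1\,d\sigma.
$$
This formula shows that $I$ vanishes on $\eps\GG$ and on each $\partial_i\GG$, and that $I(\omega\rho)=\int\omega\,d\sigma$.
\end{proof}

We can now prove the positive results of the introduction.

\begin{proof}[Proof of Theorem \ref{poly}]
By Proposition \ref{pure} and Theorem \ref{MTM}(2), the kernel of $I$ underlies a subobject of $H^0(\A^n,\FF)$. The quotient $V$ is pure of weight $\kappa\le1$. Apply Theorem \ref{weight} to the quotient map, with $f=P$ and $\omega=P^jQ$ for each $j\ge0$. The last assertion follows by taking $Q=1$, since $\int d\sigma>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a) and Corollary \ref{FC}]
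Write $n=2l+\kappa$ with $\kappa\in\{0,1\}$. After conjugation, $T$ is the group of independent rotations of the planes $(X_{2j-1},X_{2j})$ for $1\le j\le l$. Its invariants are the polynomials in
$$
R_j=\tfrac12(X_{2j-1}^2+X_{2j}^2)\qquad(1\le j\le l)
$$
and, if $\kappa=1$, in $X_n$. These variables are independent, and each $R_j$ is exponential with mean $1$. Up to a constant factor, their joint law is the measure $\sigma$ of Theorem \ref{poly} for $\Omega=[0,\infty)^l$ and $\ell=x_1+\dots+x_l$. This proves (a).

For $\kappa=0$ we have $\int x^\alpha\,d\sigma=\alpha_1!\cdots\alpha_l!=L(x^\alpha)$, which gives ${\bf FC}(l)$.
\end{proof}

\section{\bf Invariant Polynomials with Vanishing Moments}

It remains to construct the examples in Theorem \ref{main}(b). They are built from the Laurent polynomials
$$
F_N(u,\tau)=u^{-1}(1+u)\bigl(1-\tau^2(1+u)^2\bigr)^N\qquad(N\ge1).
$$
The case $N=1$ underlies Long's example in three variables \cite{L1}, and the case $N=2$ underlies a homogeneous example of van Rijn \cite{R}. What we add is that a large $N$ accommodates any character of the maximal torus.

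\begin{lemma}\label{ct}
Let $m\ge1$ and $e\in\{0,1\}$. The constant term in $u$ of $u^e\int_0^1F_N^m\,d\tau$ is zero for $e=0$ and positive for $e=1$.
\end{lemma}

\begin{proof}
The substitution $v=\tau(1+u)$ gives
$$
\int_0^1F_N^m\,d\tau=u^{-m}(1+u)^{m-1}\int_0^{1+u}(1-v^2)^{Nm}\,dv .
$$
The last integral equals $c_m+O(u^{Nm+1})$, where $c_m=\int_0^1(1-v^2)^{Nm}dv>0$. So the constant term is $c_m$ times the coefficient of $u^{m-e}$ in $(1+u)^{m-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Put $l=\lfloor n/2\rfloor$ and $Z_j=(X_{2j-1}+iX_{2j})/\sqrt2$, so that $R_j=Z_j\bar Z_j$. After conjugation, $T$ is a proper closed subgroup of the maximal torus used above. Hence it lies in the kernel of a nontrivial character $(a_1,\dots,a_l)\in\Z^l$. Changing the signs of some of the $X_{2j}$, we may assume that all $a_j\ge0$. Then $U=Z_1^{a_1}\cdots Z_l^{a_l}$ is $T$-invariant. Put $N=\max_ja_j$, and define
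$$
(S,D)=\begin{cases}\bigl(\sqrt{2R_1+X_3^2},\,X_3\bigr)&\text{if }n=3,\\ (R_1+R_2,\,R_1-R_2)&\text{if }n\ge4.\end{cases}
$$
Let $\tau=D/S$ and $Y=S^{2N}\prod_{j\ge3}R_j^N$. In both cases $\tau$ is uniform on $[-1,1]$ and independent of $Y$. The argument of $U$ is uniform and independent of $(Y,\tau,|U|)$. Set
$$
P=Y\,F_N(U,\tau)=\frac{(1+U)\bigl(S^2-D^2(1+U)^2\bigr)^N\prod_{j\ge3}R_j^N}{U},\qquad Q=U .
$$

The difference $S^2-D^2$ is $2R_1$ or $4R_1R_2$. So the numerator is congruent modulo $U$ to a constant multiple of $(R_1\cdots R_l)^N$, which is divisible by $U$. Thus $P$ is a $T$-invariant polynomial.

Averaging $P^mU^e$ over the argument of $U$ extracts its constant term in $U$. Therefore $\E(P^mU^e)$ is $\E(Y^m)>0$ times the constant term in Lemma \ref{ct}, and the lemma completes the proof.
\end{proof}

\begin{remark}\label{disk}
Theorem \ref{poly} does not extend to the unit disk. To see this, we read Long's example from \cite{L2} in polar coordinates. With $x=z\bar z$, put
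$$
P=(z-1)(\bar z+1-z\bar z)=(1-z^{-1})\bigl(x+(1-x)z\bigr).
$$
For $m\ge1$, the integral of $P^mz^e$ over the disk is $\pi/(m+1)$ times the constant term of $z^{e-m}(z-1)^{m-1}(z^{m+1}-1)$. It equals $0$ for $e=0$ and $-\pi/(m+1)$ for $e=1$.
\end{remark}

According to \cite[Conjecture 5.1]{DEZ}, a polynomial with vanishing moments should be contracted to zero by a one-parameter subgroup of ${\rm O}_n(\C)$. This is false in general by \cite{L1}, but it holds for the following class, in every dimension.

\begin{corollary}
Suppose that the closure of the ${\rm O}_n(\C)$-orbit of $P$ contains a polynomial fixed by a maximal torus of $\SO_n(\C)$. If $\E(P(X)^m)=0$ for $m\gg0$, then a one-parameter subgroup of ${\rm O}_n(\C)$ contracts $P$ to $0$. In particular, ${\bf GMC}(n)$ holds for $P$.
\end{corollary}

\begin{proof}
Maximal tori are conjugate, so the orbit closure contains a polynomial $P_0$ fixed by a maximal torus of $\SO(n)$. Each moment is an ${\rm O}_n(\C)$-invariant polynomial function of the coefficients. Hence $P_0$ has the same moments as $P$, and $P_0=0$ by Theorem \ref{main}(a). The Hilbert--Mumford criterion provides the subgroup, and the last assertion follows as in \cite[\S5]{DEZ}.
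\end{proof}

A $\chi^2$ variable with $2k$ degrees of freedom is a sum of $k$ independent exponential variables, and one more degree of freedom adds the square of a Gaussian variable. So Theorem \ref{main}(a) shows that a nonzero polynomial in independent $\chi^2$ variables has a nonzero moment of positive order, provided that at most one of the variables has an odd number of degrees of freedom. With two or more such variables the weight is at least $2$, and our method does not apply.

\begin{question}
If $\E\bigl(P(X_1^2,\dots,X_n^2)^m\bigr)=0$ for all $m\ge1$, must $P$ be zero?
\end{question}

\begin{thebibliography}{BVWZ}

\bibitem[B]{B} A. Beilinson, \emph{How to glue perverse sheaves}, in: $K$-theory, Arithmetic and Geometry, Lecture Notes in Math. 1289, Springer, 1987, 42--51.

\bibitem[BB]{BB} A. Beilinson and J. Bernstein, \emph{A proof of Jantzen conjectures}, Adv. Soviet Math. 16, Part 1 (1993), 1--50.

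\bibitem[BVWZ]{BVWZ} N. Budur, R. van der Veer, L. Wu and P. Zhou, \emph{Zero loci of Bernstein--Sato ideals}, Invent. Math. 225 (2021), 45--72; arXiv:1907.04010.

\bibitem[DEZ]{DEZ} H. Derksen, A. van den Essen and W. Zhao, \emph{The Gaussian Moments Conjecture and the Jacobian Conjecture}, Israel J. Math. 219 (2017), 917--928.

\bibitem[DK]{DK} J. J. Duistermaat and W. van der Kallen, \emph{Constant terms in powers of a Laurent polynomial}, Indag. Math. 9 (1998), 221--231.

\bibitem[E]{E} A. van den Essen, \emph{An elementary way to find a counterexample to the Jacobian Conjecture}, arXiv:2609.17795.

\bibitem[EWZ]{EWZ} A. van den Essen, D. Wright and W. Zhao, \emph{On the Image Conjecture}, J. Algebra 340 (2011), 211--224.

\bibitem[FPYZ]{FPYZ} J.-P. Fran\c{c}oise, F. Pakovich, Y. Yomdin and W. Zhao, \emph{Moment vanishing problem and positivity: some examples}, Bull. Sci. Math. 135 (2011), 10--32.

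\bibitem[Gi]{Gi} V. Ginsburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. 84 (1986), 327--402.

\bibitem[Gy]{Gy} A. Gyoja, \emph{Bernstein--Sato's polynomial for several analytic functions}, J. Math. Kyoto Univ. 33 (1993), 399--411.

\bibitem[K]{K} M. Kashiwara, \emph{$B$-functions and holonomic systems}, Invent. Math. 38 (1976), 33--53.

\bibitem[LS]{LS} D. Liu and X. Sun, \emph{The Factorial Conjecture and images of locally nilpotent derivations}, Bull. Aust. Math. Soc. 101 (2020), 71--79.

\bibitem[L1]{L1} C. D. Long, \emph{Small counterexamples to the Gaussian Moments Conjecture}, arXiv:2607.18186.

\bibitem[L2]{L2} C. D. Long, \emph{Counterexamples to the $xz$-Conjecture and the Mathieu Conjecture for ${\rm SU}(2)$}, arXiv:2607.19012.

\bibitem[M1]{M1} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).

\bibitem[M2]{M2} T. Mochizuki, \emph{Mixed twistor $D$-modules}, Lecture Notes in Math. 2125, Springer, 2015.

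\bibitem[M3]{M3} T. Mochizuki, \emph{Twistor property of GKZ-hypergeometric systems}, arXiv:1501.04146.

\bibitem[P]{P} F. Pakovich, \emph{On rational functions orthogonal to all powers of a given rational function on a curve}, Mosc. Math. J. 13 (2013), 693--731.

\bibitem[R]{R} R. van Rijn, three-variable counterexample to the Generalized Vanishing Conjecture (2026), recorded at \texttt{mathworld.wolfram.com/GeneralizedVanishingConjecture.html}.

\bibitem[S]{S} C. Sabbah, \emph{Proximit\'e \'evanescente II}, Compositio Math. 64 (1987), 213--241.

\bibitem[W]{W} M. Wilson, \emph{A face-isolation proof of the two-variable Gaussian Moments Conjecture}, arXiv:2607.23887.

\bibitem[Z]{Z} W. Zhao, \emph{Generalizations of the image conjecture and the Mathieu conjecture}, J. Pure Appl. Algebra 214 (2010), 1200--1216.

\end{thebibliography}

\end{document}
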